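\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\ii}{\mathrm i}
\newcommand{\gq}{/\!\!/}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}\newcommand{\bO}{\mathbf O}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
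\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\begin{document}
\title{Exceptional collections on quotients by a nonabelian group,\\ by way of its maximal torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $V$ be a representation of a connected complex reductive group $G$ with maximal torus $T$. Martin~\cite{Mar} showed that the cohomology ring, the intersection numbers and the indices of the quotient $V\gq G$ can be computed on the toric quotient $V\gq T$. Here we pass from $T$ to $G$ at the level of derived categories. Kawamata~\cite{Kaw} proved that every projective toric orbifold has a full exceptional collection, and we prove the corresponding theorem for nonabelian quotients.

Fix a character $\theta$ of $G$, and write $V\gq G$ for the stack $[V^{ss}(\theta)/G]$. We assume throughout that
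\begin{itemize}
\item some central cocharacter $\lambda_0$ has only positive weights on $V$ (equivalently, the moment map of the maximal torus is proper), and
\item every semistable point has finite stabilizer in $G$.
\end{itemize}
Then $V\gq G$ is a smooth proper Deligne--Mumford stack. The toric quotient $V\gq T$ may have strictly semistable points. Recall that $E_1,\dots,E_p$ is an \textbf{exceptional collection} if $\RHom(E_i,E_i)=\C$ and $\RHom(E_j,E_i)=0$ for $j>i$, and that it is \textbf{full} if it generates.

\begin{theoremA}[Exceptional collections]
Suppose that the derived group $[G,G]$ acts freely on $V^{ss}(\theta)$. Then $D^b(V\gq G)$ has a full exceptional collection. In particular, every smooth projective variety which is a free quotient $V\gq G$ has one.
\end{theoremA}

There is no condition on the rank or type of $G$, and $V\gq G$ need not be Fano. For a torus the hypothesis is empty, and the statement is Kawamata's. The hypothesis is also automatic when one reduces by unitary groups at a generic level of the moment map, whatever the representation.

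\begin{theoremB}[Generic symplectic quotients]
Let a product of unitary groups act on $V$, with a central circle acting by positive weights, and let $\mu$ be the moment map. Let $\xi$ be a rational regular value of $\mu$ in the open Weyl chamber. Then the symplectic quotient at $\xi$, with its natural structure of projective orbifold, has a full exceptional collection.
\end{theoremB}

In the toric case one moves $\theta$ along a generic line, so that each wall crossed has a one-dimensional stabilizer~\cite{BFK}. For nonabelian $G$ the parameter $\theta$ must stay Weyl-invariant, and this method stops. If the centre is one-dimensional, for instance, there is a single wall, and its stabilizer is all of $G$.

We instead embed $V$ in a self-dual representation, which has an evident exceptional collection of tautological bundles. We mutate this collection by following the critical values of an explicit function as a complex parameter varies. The main point is a monodromy formula, theorem~C, which says that the outcome does not depend on the path followed. For a torus this comes from mirror symmetry. To get from $T$ to $G$ we replace representations by Verma modules. Far from the walls of the Weyl chamber these behave like characters of $T$, and near the origin they resolve the representations of $G$. A topological argument carries the formula from the first region to the second.

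Section~\ref{s:crit} describes the critical values, and section~\ref{s:O} constructs the collections of Verma modules. The monodromy formula is proved for $T$ in section~\ref{s:ab} and for $G$ in section~\ref{s:mon}. Theorem~A is deduced in section~\ref{s:A} and theorem~B in section~\ref{s:B}. Section~\ref{s:ex} gives two examples.

\subsection*{Relation to other results}

Full exceptional collections were constructed on Grassmannians by Kapranov~\cite{Kap} and on quiver flag varieties by Craw~\cite{Cr}. Halpern-Leistner and Kemboi~\cite{HLK} asked which quotients $V\gq G$ have a full strong exceptional collection of vector bundles. They found one when $G$ has rank two and $\theta$ is close to the anticanonical character. Their stronger property fails for some toric varieties, and we claim neither strongness nor local freeness. Theorem~A also leaves open the case of stabilizers which meet $[G,G]$; that hypothesis is used only in the last step of section~\ref{s:A}.

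Several ingredients are borrowed. Zonotope windows, and the Koszul complexes relating them, come from \v{S}penko--Van den Bergh~\cite{SV1} and Halpern-Leistner--Sam~\cite{HLS}; see~\cite{BPT} for recent developments. The count of one critical point in each chamber is Varchenko's~\cite{Var}. For Grassmannians, antisymmetrized critical values appear in~\cite{GGI}. Isolating a moduli space by braiding a larger decomposition is Tevelev's method for rank two bundles~\cite{Tev}. Symmetric mirror potentials are used in~\cite{GQSX,Wu} to study symmetries of toric varieties, and section~\ref{s:ab} is close in spirit to~\cite{FZ,Han}.

\subsection*{Notation}

\begin{description}
\item[$G\supset B\supset T$] are the group, a Borel subgroup and a maximal torus; $W$ is the Weyl group, and $\rho$ is half the sum of the roots of $B$;
\item[$M\supset C$] are the character lattices of $T$ and $G$, and $\Lambda=M+\rho$;
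\item[$V(\mu)$] is the irreducible representation of highest weight $\mu$;
\item[$T^\vee$] is the torus $M_\C/2\pi\ii M$. We often refer to its point $2\pi\ii\delta$, for $\delta\in M_\R$, simply as $\delta$.
\end{description}
Objects of collections are considered up to isomorphism and shift. The span of a set of objects is the triangulated subcategory they generate.

\section{The configuration of critical values}\label{s:crit}

Choose a representation $U$ of $G$, for instance a large multiple of a faithful one, such that the weights $\beta_1,\dots,\beta_n$ of $V\oplus U$ have three properties: they generate $M$, no hyperplane contains all but one of them, and $\rho$ lies in the open zonotope
\[
Z=\Big\{\textstyle\sum a_j\beta_j:\ |a_j|<\tfrac12\Big\}.
\]
Put $d_j=0$ for the weights of $V$ and $d_j=d>0$ for those of $U$, where $d$ is so large that every $m_j:=\lambda_0(\beta_j)+2d_j$ exceeds $d_j$. Let
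\[
R=(V\oplus U)\oplus(V\oplus U)^*,\qquad S=\C[R]=\C[x_j,y_j].
\]
Grade $S$ by $\deg x_j=d_j$ and $\deg y_j=m_j-d_j$. This gives an action of $\Gm$ on $R$ which commutes with $G$ and contracts $R$ onto $V$.

The \textbf{window} of $\delta\in M_\R$ is $\Lambda_\delta=\Lambda\cap(\delta+Z)$. A \textbf{normal} is a primitive cocharacter $\lambda$ whose kernel is spanned by some of the $\beta_j$. The \textbf{walls} with normal $\lambda$ are the hyperplanes in $M_\C$ on which
$\lambda(t)\in2\pi\ii\big(\lambda(\Lambda)+\frac12\sum|\lambda(\beta_j)|\big)$.
Let $\cP\subset T^\vee$ be the complement of the walls.

\begin{definition}
For $t\in T^\vee$, consider the function
\[
\Phi=\prod_j e^{-d_ju_j}(1+e^{u_j})^{m_j}\quad\text{on}\quad
\Big\{u\in\C^n:\ \textstyle\sum u_j\beta_j\in2\pi\ii\Lambda-t\Big\}\Big/2\pi\ii\Z^n .
\]
We only consider critical points at which $\Phi\ne0$.
\end{definition}

For $\zeta\in Z$, let $f(\zeta)$ be the maximum of $\sum m_j\log(2\cos\pi a_j)$ subject to $\sum a_j\beta_j=\zeta$ and $|a_j|<\frac12$. The function $f$ is analytic, strictly concave and $W$-invariant, and it tends to $-\infty$ at the boundary. Using only the indices with $\lambda(\beta_j)=0$, we define in the same way a function $f_\lambda$ on the two facets with normal $\lambda$.

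\begin{proposition}\label{p:crit}
\begin{enumerate}
\item At $\delta\in M_\R$ there is one critical point for each $\chi\in\Lambda_\delta$. It is nondegenerate, and the logarithms of its critical value are
\[
\ell_\delta(\chi,l)=f(\chi-\delta)+\pi\ii\big(\lambda_0(\chi-\delta)+2l\big),\qquad l\in\Z .
\]
\item There is a polynomial $Q(t,z)$, monic in $z$ and with coefficients regular on $T^\vee$, whose roots for $t\in\cP$ are the critical values. They are distinct on a dense Zariski open set $\cP^\circ\subset\cP$. At every $\delta\in M_\R$ its nonzero roots are the values in~(1).
\item Let $\delta_*$ lie on exactly one wall, with normal $\lambda$. Let $\Lambda^-$ and $\Lambda^+$ be the points of $\Lambda$ on the facets of $\delta_*+\overline Z$ where $\lambda$ is least and greatest. Put $t=2\pi\ii\delta_*+\tau v$, with $v\in M_\R$ and $\lambda(v)=1$. Then the roots which vanish at $\tau=0$ are
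\[
\tau^{m}g_\chi(\tau)\quad(\chi\in\Lambda^-),\qquad m=\sum_{\lambda(\beta_j)\neq0}m_j,
\]
where $g_\chi$ is holomorphic and $\log|g_\chi(0)|=f_\lambda(\chi-\delta_*)+\mathrm{const}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A point $u$ is critical exactly when there is a $\nu\in\operatorname{Lie}T$ with
\begin{equation}\label{e:bethe}
\tfrac12m_j\tanh(u_j/2)=\nu(\beta_j)\quad\text{for all }j.
\end{equation}
Then $\Re\nu(\beta_j)$ has the sign of $r_j:=\Re u_j$. Also $\sum r_j\beta_j=-\Re t$.

\step{1. Real parameters.}
If $\Re t=0$ then $\sum r_j\Re\nu(\beta_j)=0$, so every $r_j$ vanishes. Thus $u=2\pi\ii a$ with $|a_j|<\frac12$ and $\sum a_j\beta_j=\chi-\delta$ for some $\chi\in\Lambda_\delta$. On this polytope
$\log\Phi=\sum m_j\log(2\cos\pi a_j)+\pi\ii\lambda_0(\chi-\delta)$, and (1) follows by concavity.

\step{2. Finiteness.}
By~\eqref{e:bethe}, the critical points for all $t$ together are parametrized by an affine open subset of $\operatorname{Lie}T$. Take a sequence of them along which $t$ converges. If $r$ were unbounded, a limit $r'$ of $r/|r|$ would satisfy $\sum r'_j\beta_j=0$. Then $0=\sum r'_j\nu(\beta_j)$ would tend to $\frac12\sum m_j|r_j'|>0$. So $r$ is bounded, and hence so is $\Phi$. If $\nu$ is unbounded, then along a subsequence $e^{u_j}\to-1$ for all $\beta_j$ outside the kernel of some normal, and the limit of $t$ lies on a wall.

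The critical scheme is therefore finite over $\cP$. It is also flat, being smooth of the same dimension as $\cP$. Let $Q$ be the characteristic polynomial of $\Phi$. Its coefficients are locally bounded near the walls, so they extend to $T^\vee$. The functions $f(\chi-\delta)$ of $\delta$ have different gradients for different $\chi$, so the roots are generically distinct. The last assertion of~(2) follows by continuity.

\step{3. A wall.}
For $\lambda(\beta_j)\ne0$ substitute $u_j=-\pi\ii\sgn\lambda(\beta_j)+\tau u_j'$. Then $\tau^{-m}\Phi$ is holomorphic in $\tau$. At $\tau=0$ it is a constant times the product of two functions in separate variables. One is the analogue of $\Phi$ for the facet. The other is $\prod (u'_j)^{m_j}$ on the hyperplane $\sum\lambda(\beta_j)u_j'=-1$, which has one nondegenerate critical point. Applying (1) to the facet and then the implicit function theorem, we obtain the stated roots. They are all the roots vanishing at $\tau=0$, because the window for small $\tau\in-\ii\R_{>0}$ is $\Lambda_{\delta_*}\cup\Lambda^-$.
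\end{proof}

\subsection{Transport of collections}

The \textbf{configuration} of $t$ is the $2\pi\ii$-periodic set of logarithms of the nonzero roots of $Q(t,\cdot)$. Order it by increasing imaginary part, which we call \textbf{height}, and break ties by decreasing real part. A \textbf{collection at $t$} is an exceptional collection indexed by this ordered set.

Collections are \textbf{transported} along paths in $\cP^\circ$ by the usual rule. When two points exchange places in the order, the one on the right keeps its object, and the object of the other is mutated through it. By the braid relations for mutations, the result depends only on the homotopy class of the path. Transport commutes with equivalences of categories. The same rule transports semiorthogonal sequences of \textbf{blocks}, by which we mean spans of finite, possibly empty, exceptional collections.

A \textbf{near-real path} is obtained as follows. Take a piecewise linear path in $M_\R$, with ends in $\cP^\circ$, which crosses walls transversally and one at a time. Replace each crossing by a small semicircle in the variable $\tau$, and perturb the result slightly into $\cP^\circ$. At each crossing we choose the sign of $\lambda$ so that the semicircle lies in $\Re\tau\le0$. By proposition~\ref{p:crit}, up to homotopy the configuration undergoes moves of two kinds.
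\begin{itemize}
\item[(a)] The points slide along horizontal lines, which move up or down together. Points which would collide, having the same height and the same value of $f$ or $f_\lambda$, braid among themselves.
\item[(b)] At a wall, the points labelled by $\Lambda^-$ lie far to the left of the others. They move rigidly down by $\pi m$, and $\chi$ is relabelled $\chi^+=\chi+\sum\sgn\lambda(\beta_j)\,\beta_j\in\Lambda^+$. The inverse move may also occur.
\end{itemize}

We will use the following standard fact twice.

\begin{lemma}\label{l:quot}
Let $\cN$ be the span of triangulated subcategories $\cN_1,\cN_2$ with $\RHom(\cN_2,\cN_1)=0$. If $\RHom(E,\cN_1)=0=\RHom(\cN_2,E')$, then $\RHom(E,E')$ is unchanged on passing to the quotient by $\cN$.
\end{lemma}

\begin{proof}
Dividing by $\cN_2$ does not change morphisms into $E'$ or into $\cN_1$. Dividing next by $\cN_1$ does not change morphisms out of $E$.
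\end{proof}

\section{Windows of Verma modules}\label{s:O}

\subsection{Some facts about category $\bO$}

Let $\bO$ be the Bernstein--Gelfand--Gelfand category with weights in $M$~\cite{Hum}. For $\chi\in\Lambda$, let $M_\chi$ be the Verma module of highest weight $\chi-\rho$. We work in the derived category of graded $S$-modules with a compatible action of $\mathfrak g$ which makes them sums of objects of $\bO$, and within it in the span of the objects
\[
P_\chi(l)=S(l)\otimes M_\chi .
\]
Morphisms are given by $\RHom(P_\chi(l),P_\mu(l'))=\RHom_\bO(M_\chi,S_{l'-l}\otimes M_\mu)$. When $G=T$ these objects are line bundles on $[R/T\times\Gm]$, with maps
\[
x_j:P_\chi(l)\to P_{\chi+\beta_j}(l+d_j),\qquad y_j:P_\chi(l)\to P_{\chi-\beta_j}(l+m_j-d_j).
\]
Both raise $\lambda_0(\chi)+2l$ by $m_j$. Since $\lambda_0$ is central, it follows for any $G$ that morphism spaces are finite-dimensional, and that only the constants in $S$ contribute unless $\lambda_0(\chi)+2l$ strictly increases.

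Call $\chi\mapsto s_\alpha\chi$ a \textbf{lowering} if $\alpha$ is a positive root and $\langle\chi,\alpha^\vee\rangle>0$. We use four known facts.

\begin{description}
\item[(Linkage)] $\Ext^*_\bO(M_\chi,M_\chi)=\C$, and $\Ext^*_\bO(M_\chi,M_\mu)=0$ unless $\chi$ is obtained from $\mu$ by lowerings. Ext groups in $\bO$ agree with those of $(\mathfrak g,T)$-modules~\cite{Hum,Del}.

\item[(Integrable quotients)] The inclusion $J$ of $D^b[R/G\times\Gm]$ has a left adjoint $\Pi$, the derived maximal locally finite quotient. By Kostant's theorem, $\Pi P_\chi(l)$ is zero if $\chi$ is singular, and otherwise is a shift of $S(l)\otimes V(w\chi-\rho)$, where $w\chi$ is dominant. By the BGG resolution, $J$ of this object lies in the span of the $P_{w'\chi}(l)$, $w'\in W$. Poincar\'e duality for $(\mathfrak g,T)$-cohomology, applied to $E^\vee\otimes_SP$, gives
\begin{equation}\label{e:ambi}
\RHom(JE,P)\cong\RHom(E,\Pi P)[-\dim G/T].
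\end{equation}

\item[(Change of Borel)] Let $B'\supset T$ differ from $B$ by one root $\alpha$ of $B$. Let $M'_\chi$ be the Verma module for $B'$ of highest weight $\chi-\rho'$. Arkhipov's functor, given on modules with Verma flags by $N\mapsto N[e_\alpha^{-1}]/N$, is a derived equivalence from the category for $B'$ to the one for $B$. It commutes with tensoring by finite-dimensional modules. It takes $M'_\chi$ to $M_\chi$ if $\langle\chi,\alpha^\vee\rangle\le0$. Otherwise it takes $M'_\chi$ to a module receiving a map from $M_\chi$ whose kernel and cokernel are $M_{s_\alpha\chi}$~\cite{AL,AS,CM}. The same formula defines an equivalence on our $S$-modules, linear over the semi-invariants in $S$.

\item[(Fusion)] If $\mu$ is antidominant and $A$ is a finite-dimensional representation, then $\RHom_\bO(M_\chi,A\otimes M_\mu)$ lies in degree zero, and taking the leading coefficient identifies it with the weight space $A_{\chi-\mu}$. Translate all labels by $r\gamma$, for a generic antidominant $\gamma\in M$. Then composition is a rational function of $r$, whose value at $r=\infty$ is the tensor product of weight vectors~\cite{EV,ES}.
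\end{description}

\subsection{The standard collections}

Let $\delta$ be strictly antidominant. If $\chi\mapsto s_\alpha\chi$ is a lowering, then $0<\langle\chi,\alpha^\vee\rangle<\langle\chi-\delta,\alpha^\vee\rangle$, and so
\begin{equation}\label{e:between}
s_\alpha\chi-\delta\ \text{ lies strictly between }\ \chi-\delta\ \text{ and }\ s_\alpha(\chi-\delta).
\end{equation}
Thus lowerings preserve $\Lambda_\delta$ and strictly increase $f(\chi-\delta)$. By linkage, if $\delta$ lies in $\cP^\circ$ we obtain a collection $\cE_\delta$ at $\delta$ by attaching $P_\chi(l)$ to the point $\ell_\delta(\chi,l)$. Let $\cW_\delta$ be its span.

Put $N=[R^{ss}(\theta)/G\times\Gm]$, and let $\overline\Pi$ denote $\Pi$ followed by restriction to $N$.

\begin{proposition}\label{p:real}
Take a near-real path from $\delta$ to $\delta'$ in the open antidominant chamber. It transports $\cE_\delta$ to $\Theta(\cE_{\delta'})$, for some equivalence $\Theta:\cW_{\delta'}\to\cW_\delta$. If $\lambda(\theta)<0$ at every crossing, then $\overline\Pi\Theta E\cong\overline\Pi E$ for all $E$.
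\end{proposition}

\begin{proof}
\step{1. Moves of type (a).}
Lowerings strictly increase $f$. At a wall, \eqref{e:between} shows that a lowering applied to $\Lambda^\pm$ lands in $\Lambda_{\delta_*}$ if $\lambda(\alpha)\ne0$, and otherwise stays in the facet and strictly increases $f_\lambda$. So colliding points carry mutually orthogonal objects, and braiding them changes nothing.

\step{2. Koszul complexes.}
Consider a move of type (b). Let $B'$ be the Borel subgroup for which $\lambda$ is dominant and which agrees with $B$ on the roots killed by $\lambda$. Primes will refer to $B'$. The coordinates of positive $\lambda$-weight, one from each pair $x_j,y_j$ with $\lambda(\beta_j)\ne0$, span a $B'$-module. Let $\overline S$ be the quotient of $S$ by them. For $\chi\in\Lambda^-$ put
\[
K_\chi(l)=U(\mathfrak g)\otimes_{U(\mathfrak b')}\big(\overline S(l)\otimes\C_{\chi-\rho'}\big).
\]
Inducing the Koszul resolution of $\overline S$ builds this module from one copy of $P'_\chi(l)$, one copy of $P'_{\chi^+}(l^+)$, and objects with labels in $\Lambda_{\delta_*}$. Here $\lambda_0(\chi^+)+2l^+=\lambda_0(\chi)+2l-m$, so $(\chi^+,l^+)$ is the label at which the move ends.

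The module $K_\chi(l)$ is filtered by Verma modules whose labels have $\lambda$-value at most $\lambda(\chi)$. By linkage,
\[
\RHom(P'_\mu(l'),K_\chi(l))=0\quad\text{if }\lambda(\mu)>\lambda(\chi).
\]
By adjunction and the self-duality of the Koszul complex, $\RHom(K_\chi(l),P'_\mu(l'))$ is a shift of a graded piece of the $(\chi^+-\rho')$-weight space of $H^*(\mathfrak n',\overline S\otimes M'_\mu)$. All weights of this cohomology have $\lambda$-value at most $\lambda(\mu-\rho')$. Therefore
\[
\RHom(K_\chi(l),P'_\mu(l'))=0\quad\text{if }\lambda(\mu)<\lambda(\chi^+).
\]
Let $\cN'$, $\cW'_\pm$ and $\overline\cW{}'$ be the spans of the objects labelled by $\Lambda_{\delta_*}$, by $\Lambda_{\delta_*}\cup\Lambda^\pm$, and by all three sets. By the two vanishing statements, $\cW'_+$ and $\cW'_-$ embed fully faithfully in the quotient of $\overline\cW{}'$ by the $K_\chi(l)$. Each of them generates this quotient. We get an equivalence $\cW'_+\to\cW'_-$ which is the identity on $\cN'$, and which takes $P'_{\chi^+}(l^+)$ to a shift of $P'_\chi(l)$ modulo $\cN'$.

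\step{3. Returning to $B$.}
Compose the equivalences along a minimal gallery from $B'$ to $B$. Each root $\alpha$ crossed is positive for $B$ and has $\lambda(\alpha)\ne0$. By~\eqref{e:between}, the correction terms $M_{s_\alpha\chi}$ have labels in $\Lambda_{\delta_*}$. So the composite takes $\cN'$ onto the corresponding span $\cN$ for $B$, and takes $P'_\chi(l)$ to $P_\chi(l)$ modulo $\cN$ for $\chi\in\Lambda^\pm$. Step 2 thus gives an equivalence $\Theta:\cW_+\to\cW_-$ with the same two properties.

\step{4. Comparison with the mutation.}
The move leaves the objects in $\cN$ alone, and replaces $P_\chi(l)$ by an object $E$ which agrees with it modulo $\cN$. Split $\cN$ into the parts $\cN_1$ and $\cN_2$ before and after the final position of the point. Both $E$ and $\Theta P_{\chi^+}(l^+)$ have no morphisms to $\cN_1$ and none from $\cN_2$, and they agree modulo $\cN$. By lemma~\ref{l:quot} they are isomorphic.

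Finally, suppose $\lambda(\theta)<0$. The semi-invariants which define $R^{ss}(\theta)$ then have positive $\lambda$-weight, so they vanish in $\overline S$. They annihilate $K_\chi(l)$, and hence also its image under the functors of step 3 and $\Pi$. This image is therefore zero on $N$, which proves the last claim.
\end{proof}

\section{The abelian case}\label{s:ab}

In this section we replace $G$ by $T$, keeping $R$ and $\Lambda$. We write $\cE^T_\delta$ for the resulting collection of line bundles.

\begin{proposition}\label{p:ab}
Let $\delta\in M_\R$ lie in $\cP^\circ$. A loop in $\cP^\circ$ at $\delta$ which is contractible in $\cP$ transports $\cE^T_\delta$ to itself.
\end{proposition}

\subsection{Some facts from toric mirror symmetry}

Let $b_1,\dots,b_q$ generate a lattice $M'$ and lie in an open half-space, and put $\kappa=\sum b_j$. Let $\eta'$ lie in a GIT chamber whose closure contains $\kappa$ and for which no coordinate hyperplane is unstable. The quotient is a projective toric orbifold $Y$ whose fan is a star-shaped triangulation. Write $\iota:\partial\to Y$ for its toric boundary, and $\omega=\cO(-\kappa)$. For $t'\in M'_\C$ and $\delta'\in M'_\R$ put
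\begin{align*}
H_{t'}&=\Big\{z\in(\C^*)^q:\ \textstyle\sum(\log z_j)b_j\in2\pi\ii M'-t',\ \ \sum z_j=1\Big\},\\
\mathbb S_{\delta'}&=\Big\{a\in\R^q:\ \textstyle\sum a_jb_j\in M'-\delta'\Big\}\Big/\Z^q .
\end{align*}
Let $\mathbb L_{\delta'}$ be the Fang--Liu--Treumann--Zaslow Legendrian in the cosphere bundle of $\mathbb S_{\delta'}$. For each cone of the fan, it contains the nonnegative combinations of the corresponding $da_j$, at the points where those $a_j$ are integers. We use the following results.

\begin{description}
\item[(Families)] Over the set where $H_{t'}$ is nondegenerate for its Newton polytope, the $H_{t'}$ form a locally trivial family of Liouville manifolds, and their derived wrapped Fukaya categories form a local system~\cite{SV2}. A continuous family of Lagrangian spheres is a flat section of it. Vanishing cycles change under Hurwitz moves by Dehn twists, and these act as spherical twists~\cite[\S\S16--17]{Sei}.

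\item[(Skeleta)] Let $t'=r\eta'+2\pi\ii\delta'$ with $r\gg0$. Tailoring deforms $H_{t'}$ to a Liouville manifold in which a neighbourhood of the skeleton embeds in the cosphere bundle, as a Liouville hypersurface with skeleton $\mathbb L_{\delta'}$. For $\delta'=0$ the positive real locus becomes the cosphere at $a=0$. See~\cite{GS}, and for arbitrary $\delta'$ see~\cite{Zh,SV2}. The cut-off functions and K\"ahler potentials in these constructions depend only on the $|z_j|$, so the construction is continuous in $\delta'$. By~\cite{GPS1} the wrapped categories of the pairs $(T^*\mathbb S_{\delta'},\mathbb L_{\delta'})$ then form a local system, compatibly with the functors to them from the categories of the $H_{t'}$. A continuous family of conical discs avoiding $\mathbb L_{\delta'}$ is a flat section.

\item[(Mirror equivalence)] At $\delta'=0$ this functor is identified with $\iota_*:D^b(\partial)\to D^b(Y)$~\cite{GS,GPS2,Ku}. The cosphere at $0$, which is the microlocalization of the skyscraper sheaf, corresponds to $\cO_\partial$. Cotangent fibres corepresent stalks~\cite{GPS2}, and stalks are read off from the coherent-constructible correspondence~\cite{FLTZ,Ku}. Thus the fibre at $a\in(0,1)^q$ corresponds to $\cO(\sum a_jb_j)$, and a small geodesic push-off of the fibre at $0$, in one of the two directions, corresponds to $\cO$.
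\end{description}

The conventions in these sources differ by an overall duality and by twists with fixed powers of $\omega$. Twists will not matter. A duality would exchange spherical twists with their inverses, and we determine this sign directly in step 5 below.

\subsection{The proof of proposition~\ref{p:ab}}

\begin{proof}
By periodicity it suffices to follow the objects in one period. Their transport involves only objects $P_\chi(l)$ with $l$ in an interval of some length $L$, which we may translate as we please. We call these objects, and their span, \textbf{the range}. We allow $L$ to be enlarged, independently of the integer $k$ chosen next.

\step{1. A toric orbifold.}
Adjoin $k$ coordinates $w_i$ of $T$-weight zero and degree one. Let $M'=M\oplus\Z$, and let the $b_j$ be $(\beta_j,d_j)$, $(-\beta_j,m_j-d_j)$ and $k$ copies of $(0,1)$. Then $\kappa=(0,D)$, where $D=k+\sum m_j$. Take $\eta\in M$ not killed by any normal, and $\eta'=(\epsilon\eta,1)$ with $\epsilon>0$ small. No coordinate hyperplane is unstable, since the $\pm\beta_j$ positively span $M_\R$ even after one is removed. This defines $Y$. We take $k$ large, and such that $\dim\partial$ is odd.

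The stack $Y$ is the complement of $F\times\{0\}$ in $[R^{ss}(\eta)\times\C^k/T\times\Gm]$, where $F$ is the zero set of the invariants of positive degree. For $\chi,\mu\in\Lambda_\delta$ we have $|\lambda(\chi-\mu)|<\sum|\lambda(\beta_j)|$ for every cocharacter $\lambda\ne0$. By the quantization theorem~\cite{Tel,HL}, restriction to $R^{ss}(\eta)$ therefore does not change morphisms in $\cE^T_\delta$. The local cohomology of a line bundle along $F$ is bounded above in degree, because $[R^{ss}(\eta)/T]$ is proper over $\operatorname{Spec}S^T$. The local cohomology of $\C[w]$ at $0$ lies in degrees at most $-k$. So for $E,E'$ in the range, pulled back to $Y$, we have
\[
\RHom_Y(E,E')=\bigoplus_{j\ge0}\RHom(E,E'(-j))\otimes\C[w]_j .
\]
Suppose $E,E'$ are adjacent objects, in this order, which are about to be exchanged. Then $E'(-j)$ precedes $E$ for $j>0$, so only $j=0$ contributes, and $\RHom_Y(E',E)=0$. By Serre duality,
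$\RHom_\partial(E,E')=\RHom_Y(E,E')=\RHom(E,E')$.
Hence restriction to $\partial$ turns left and right mutations into spherical twists and their inverses.

\step{2. The mirror family.}
Choose a wall bounding the chamber of $\delta$, a generic point $\delta_*$ of that face, and $\chi_0\in\Lambda_{\delta_*}$. Such a $\chi_0$ exists, because at least two $\beta_j$ have $\lambda(\beta_j)\ne0$, so the Koszul complexes of section~\ref{s:O} have intermediate terms. Write $t'=(t-2\pi\ii\chi_0,\,t_0)$, and write $x_j,y_j,w_i$ also for the coordinates $z_j$. For fixed $t$ the $H_{t'}$ are, after rescaling, the fibres of the function $\sum z_j$.

A singular point of $H_{t'}$ has
\[
x_j=\nu(\beta_j)+d_jp,\qquad y_j=-\nu(\beta_j)+(m_j-d_j)p,\qquad w_i=p
\]
for some $(\nu,p)$, and summing gives $Dp=1$. With $e^{u_j}=x_j/y_j$, these equations say that $u$ is a critical point of $\Phi$, and that $e^{t_0}$ is a fixed positive multiple of $\Phi(u)$. A degeneracy on a proper face of the Newton polytope gives the same equations, with the coordinates outside the face replaced by zero and with $Dp=0$. Then $e^{u_j}=-1$ whenever $\nu(\beta_j)\ne0$, so $t$ lies on a wall.

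For $t\in\cP$, therefore, the degenerate values of $t_0$ form the configuration of $t$, up to a real translation. Each point has a vanishing cycle, defined by the ray which runs to the right and passes just above any point in its way. These cycles change by Hurwitz moves exactly when the transport rule prescribes mutations.

Let $\Omega$ be the contractible region in which $\Re t\in\R_{>0}\eta$ and $t_0$ lies to the right of the configuration. It meets no wall. It contains $r\eta'+2\pi\ii M'_\R$ for $r\gg0$, since $\epsilon$ is small and the coefficients of $Q$ are Laurent polynomials. Through $\Omega$ we identify the Fukaya categories of its fibres, and of the adjacent fibres with $\Re t=0$, with $D^b(\partial)$.

\step{3. Positive spheres.}
For $c\in M'$, let $\Sigma_c$ be the positive real sphere in a fibre over $\Omega$ with $\Im t'=2\pi c$. Put $Z'=\{\sum a_jb_j:0<a_j<1\}$. We claim that there is an $e\in\{0,1\}$ such that $\Sigma_c$ corresponds to $\cO_\partial(c)$, up to a fixed power of $\omega$, whenever $c+e\kappa\in Z'$.

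Start at $\delta'=c$ with the push-off of the fibre at $0$ through a small signed distance $\varrho$. Move its centre to $(\tau,\dots,\tau)$, with $\tau$ small and of the sign of $\varrho$, while changing $\delta'$ to $c-\tau\kappa$. Then shrink $\varrho$ to zero. The Legendrian stays off $\mathbb L_{\delta'}$: at its point with covector $\sum c_j\,da_j$, $c_j\ge0$, all the $a_j$ are small and $\sum c_ja_j$ is nonzero.

We now have a cotangent fibre at a point of $(0,1)^q$ near $(e,\dots,e)$, where $e$ depends only on the sign of $\varrho$. Move this point within $(0,1)^q$ to a point $a$ with $\sum a_jb_j=c+e\kappa$, keeping $\delta'=c+e\kappa-\sum a_jb_j$. We arrive at $\delta'=0$ without meeting $\mathbb L_{\delta'}$. So the monodromy from $c$ to $0$ takes $\cO$ to $\cO(c)$, up to a fixed power of $\omega$.

This monodromy commutes with the Serre functor, and $\iota_*\cO_\partial$ is the cone of $\omega\to\cO$. Hence $\iota_*\Sigma_c$ is, up to the same ambiguity, the restriction of $\cO(c)$ to an anticanonical divisor. As it is pushed forward from $\partial$, that divisor is $\partial$. This proves the claim.

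For $\chi\in\delta_*+\overline Z$ we have $\chi-\chi_0\in2Z$, so $(\chi-\chi_0,l)\in Z'$ whenever $\sum m_j<l<k$. We translate the range so that the claim applies to $c=(\chi-\chi_0,l)$ for all these $\chi$ and all $l$ in the range.

\step{4. The vanishing cycles.}
We claim that at any real parameter $\delta_1$ in $\cP^\circ$, the vanishing cycle of $\ell_{\delta_1}(\chi,l)$ is $\Sigma_{(\chi-\chi_0,l)}$. Move $\delta_1$ along the segment to $\chi$, keeping $\Re t$ equal to a very small positive multiple of $\eta$. By proposition~\ref{p:crit}, our critical point persists and stays nondegenerate. All points of the configuration, except those far to the left, stay very close to horizontal lines spaced $\pi$ apart.

Use the vanishing path which rises by a small fixed amount and then runs horizontally to the right. Over the rising part, take the vanishing cycle in a Morse chart. The horizontal part meets no critical value. This gives a continuous family of Lagrangian spheres. At the end our critical point is real and positive, and its value lies furthest to the right, because $f$ has its unique maximum at $0$. Its vanishing cycle is then the positive sphere.

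\step{5. The sign.}
By steps 3 and 4, the vanishing cycles at $\delta$ are the restrictions to $\partial$ of the objects of $\cE^T_\delta$, up to a common twist. Either every Hurwitz move acts as the mutation prescribed by transport, or every one acts by the inverse twist. Suppose the latter, and cross the wall at $\delta_*$ through $\Omega$. A facet object is then twisted past a sequence of line bundles.

The Euler form of $\partial$ is skew, so the inverse twist adds in $K$-theory the multiple which a mutation would subtract. By step 1 and induction these multiples are nonnegative, being sums of dimensions of spaces of polynomials. At least one is positive, because the Koszul complex has intermediate terms. The result therefore has rank greater than one. But by steps 3 and 4 it is a line bundle. So Hurwitz moves act as the prescribed mutations.

\step{6. Conclusion.}
Our loop is contractible in $\cP$, so it acts trivially on the Fukaya category of a fibre with $\Re t_0\gg0$. Let $P$ and $E$ be the objects at the same point before and after transport. We have shown that $P|_\partial\cong E|_\partial$, after a shift bounded independently of $k$.

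The obstruction to extending this isomorphism to $Y$ lies in
$\Ext^1(P,E\otimes\omega)=\Ext^{\dim Y-1}(E,P)^*$.
This vanishes for large $k$, since $E$ is a complex which does not depend on $k$. The cone of an extension $P\to E$ has proper support in the open torus, hence finite support. It lies in the range, so it receives no morphisms from a line bundle late enough in the enlarged range. It is therefore zero. By step 1, $P\cong E$ on $R\times\C^k$, and we restrict to $w=0$.
\end{proof}

\section{The monodromy formula}\label{s:mon}

A \textbf{slice} is a coset in $T^\vee$ of the subtorus $C_\C/2\pi\ii C$. By generic topological triviality, the pair $(\cP,\cP^\circ)$ is a locally trivial fibration over a dense Zariski open set of slices. Call $t\in\cP^\circ$ \textbf{generic} if its slice belongs to this set. For such $t$, write $\cP_t\supset\cP^\circ_t$ for the intersections with its slice, and put
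\[
\Gamma_t=\ker\big(\pi_1(\cP^\circ_t,t)\to\pi_1(\cP_t,t)\big).
\]
We shrink the open set so that no two walls share a component in a generic slice. Generic points are dense in $M_\R$.

\subsection{From $T$ to category $\bO$}

\begin{proposition}\label{p:transfer}
If $\delta$ is generic and strictly antidominant, then $\Gamma_\delta$ fixes $\cE_\delta$.
\end{proposition}

\begin{proof}
\step{1. The statement does not depend on $\delta$.}
Join two such points $\delta,\delta'$ by a near-real path in the antidominant chamber. We may perturb it to consist of generic points. By local triviality, conjugation by this path identifies the images of $\Gamma_\delta$ and $\Gamma_{\delta'}$ in the fundamental groupoid of $\cP^\circ$. By proposition~\ref{p:real} the path transports $\cE_\delta$ to $\Theta(\cE_{\delta'})$. So $\Gamma_\delta$ fixes $\cE_\delta$ if and only if $\Gamma_{\delta'}$ fixes $\cE_{\delta'}$.

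It is thus enough to treat $\delta+r\gamma$ for a single large integer $r$, with $\gamma\in M$ as in the fusion property. All of these are the same point of $T^\vee$.

\step{2. Finitely many loops suffice.}
The space $\cP_\delta$ is the complement of a complexified real toric arrangement. By Salvetti's description of such complements, its fundamental group is generated by finitely many near-real loops $g_i$ in the slice. Each comes from a path from $\delta$ to $\delta+c$ inside $\delta+C_\R$, for some $c\in C$, and $\cE_{\delta+c}=\cE_\delta\otimes c$. By proposition~\ref{p:real}, each $g_i$ therefore acts on each $\cE_{\delta+r\gamma}$ as an autoequivalence does.

The group $\pi_1(\cP^\circ_\delta)$ is finitely generated, so it is generated by the $g_i$ and finitely many elements $h_j\in\Gamma_\delta$. Add to the $h_j$ a finite set of words in the $g_i$ which are defining relations for $\pi_1(\cP_\delta)$. Then $\Gamma_\delta$ is generated by the conjugates of the $h_j$ by words in the $g_i$. Transport commutes with autoequivalences, so it suffices to show that each $h_j$ fixes $\cE_{\delta+r\gamma}$ for all large $r$.

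\step{3. Semicontinuity.}
The transport of one period along $h_j$ takes place in the span of finitely many objects $P_{\chi+r\gamma}(l)$. By the fusion property, for large $r$ their derived endomorphism algebra $A_r$ lies in degree zero and has a basis independent of $r$. Its structure constants are rational in $r$, and $A_\infty$ is the corresponding algebra for $\cE^T_\delta$.

Perform the mutations over the local ring of $\mathbb P^1$ at $r=\infty$; they commute with base change. By proposition~\ref{p:ab}, each resulting perfect complex specializes at $\infty$ to a shift of the appropriate projective module. By Nakayama's lemma it is itself a shift of that projective module. The same then holds for all but finitely many $r$.
\end{proof}

\subsection{From category $\bO$ to $G$}

We now restrict to central parameters $t\in C_\C$. These may all lie on some walls, namely on those whose normals vanish on $C$. Call $t\in C_\C$ \textbf{regular} if it lies on no other wall, and $Q(t,\cdot)$ has the largest number of distinct nonzero roots occurring on $C_\C$. Along a path of regular parameters the configuration moves continuously, with constant multiplicities.

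Since $V^{ss}(\theta)$ is unchanged by a small perturbation of $\theta$, we may assume that $\lambda(\theta)\ne0$ for every normal which does not vanish on $C$. Let $\sigma\subset C_\R$ be the open cone on which these normals have the same signs as at $\theta$.

Let $\delta_0\in C_\R$ be regular. For each point $\ell$ of its configuration, let $\cG_\ell$ be the span of the bundles
\[
S(l)\otimes V(\chi-\rho),\qquad \chi\in\Lambda_{\delta_0}\text{ strictly dominant},\quad\ell_{\delta_0}(\chi,l)=\ell .
\]
These bundles are exceptional and mutually orthogonal, and $\cG=(\cG_\ell)$ is a semiorthogonal sequence of blocks. For every cocharacter $\lambda\ne0$, the weights $\mu$ of these representations satisfy
\[
2|\lambda(\mu-\delta_0)|<\sum_j|\lambda(\beta_j)|-\sum_{\alpha>0}|\lambda(\alpha)| .
\]
So by the quantization theorem~\cite{Tel,HL,HLS}, restriction to $N$ is fully faithful on the span of $\cG$. We regard this span as a full subcategory $\cD\subset D^b(N)$.

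\begin{theoremC}[Monodromy formula]
Let $c\in C$. Take any path of regular central parameters from $\delta_0$ to $\delta_0+c$ whose real part lies in $\sigma$, except at the two ends. It transports $\cG$ to $\cG\otimes c$.
\end{theoremC}

\begin{proof}
Choose a generic, strictly antidominant $\delta$ very close to $\delta_0$. Translate the path into the slice of $\delta$, and perturb it into $\cP^\circ_\delta$. Each point of the old configuration becomes a tight cluster. Any additional points stay far to the left, so they never affect the objects of the clusters. Thus the spans $\cC_\ell$ of the clusters in $\cE_\delta$ are transported as blocks along the original path.

The labels in each cluster form a $W$-invariant set, since $\ell_{\delta_0}(\chi,l)$ is $W$-invariant. Hence $J\cG_\ell\subset\cC_\ell$, and $\Pi\cC_\ell$ spans $\cG_\ell$. These two properties survive a mutation of blocks. Indeed $\Pi$ is adjoint to $J$ on both sides up to shift, by~\eqref{e:ambi}. So both functors preserve the left and right orthogonals of corresponding blocks, and they take mutation triangles to mutation triangles. The transported $\cG_\ell$ is therefore spanned by $\overline\Pi$ of the transported $\cC_\ell$.

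No wall meets the convex part of the slice where $\Re t\in\sigma$. So our path is homotopic in $\cP_\delta$ to a near-real path from $\delta$ to $\delta+c$ which passes every wall on the side of $\theta$. With our sign convention, this means that $\lambda(\theta)<0$ at each crossing. By proposition~\ref{p:transfer} the two paths have the same effect on $\cE_\delta$. By proposition~\ref{p:real}, after applying $\overline\Pi$ this effect is to replace $\cE_\delta$ by $\cE_{\delta+c}=\cE_\delta\otimes c$.
\end{proof}

\section{The exceptional collection on the quotient}\label{s:A}

\begin{proof}[Proof of theorem~A]
Write $X=V\gq G$, and assume it is nonempty. Let $R_+$ be the part of $R$ of positive $\Gm$-weight, and put
\[
N^\circ=[V^{ss}\times R_+/G\times\Gm].
\]
This is an open substack of $N$, with a projection $p:N^\circ\to X$. Choose $\delta_0$ regular and close to $0$, so that $\rho\in\Lambda_{\delta_0}$ and $\cD$ contains the structure sheaf. The category $\cD$ is preserved by the twists $(l)$, and by theorem~C it is preserved by $\otimes\,c$ for all $c\in C$. Write $\Psi$ for $\otimes\,\theta$.

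\step{1. The configuration at infinity.}
Perturb $\theta$ so that the finitely many characters of $C_\C/2\pi\ii C$ which occur in $Q$ take distinct values on it. Divide $Q$ by the one which is largest in the direction $\theta$. As $s\to\infty$, the result converges, uniformly on $\Re t=s\theta$, to a nonzero polynomial in $z$ with constant coefficients. For large $s$ the points of the configuration are therefore of three kinds:
\textbf{outer} points, far to the right;
\textbf{inner} points, close to a fixed discrete periodic set; and
\textbf{deep} points, far to the left.

Transport $\cG$ to $t_1=2\pi\ii\delta_0+s\theta$ with $s$ large, through the half-plane $\Re s>0$ of this line. We obtain a semiorthogonal decomposition $\cG'$ of $\cD$ into blocks. By theorem~C, a path from $t_1$ to $t_1+2\pi\ii c$ with real part near $s\theta$ transports $\cG'$ to $\cG'\otimes c$.

Blocks are mutated only through blocks on their right. So the span $\cB$ of the outer blocks is preserved by $C$, and so is the span $\cB'$ of the outer and inner blocks. Choose a height $y_0$ away from the inner points, and let $\cA$ be the span in $\cD/\cB$ of the inner blocks with heights in $(y_0,y_0+2\pi)$. Then $\cA$ is also preserved by $C$. By lemma~\ref{l:quot}, the remaining blocks embed semiorthogonally in $\cD/\cB$ and in $\cD/\cB'$. In particular $\cA$ has a full exceptional collection. We will show that $\cA\cong D^b(X)$.

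On our line the roots of $Q$ are Puiseux series in $e^{-s}$. As $\Im s$ increases, the outer points therefore rise and the deep points fall, with speeds bounded away from zero. Compare them with a horizontal line which moves in the same direction more slowly. Write a subscript $\ge y$ for the span of the blocks of height at least $y$. We obtain a constant $v>0$ such that, for all $y$,
\begin{equation}\label{e:drift}
\Psi^{-1}\cB_{\ge y}\subset\cB_{\ge y+v},\qquad
\Psi(\cD/\cB')_{\ge y}\subset(\cD/\cB')_{\ge y+v}.
\end{equation}
The twist $(1)$ raises all heights by $2\pi$.

\step{2. The deep blocks vanish.}
Choose homogeneous sections of a power $\theta^a$, of degrees at least zero, with no common zero on $N$. Their Koszul complex is exact. So every $E\in\cD$ lies in the span of the $\Psi^{ja}E(l)$ with $j\ge1$ and $l\ge0$. By~\eqref{e:drift}, an object of $(\cD/\cB')_{\ge y}$ then lies in $(\cD/\cB')_{\ge y+v}$. Iterating, it is zero. Hence $\cD=\cB'$, and the $\cA(l)$, $l\in\Z$, form a semiorthogonal decomposition of $\cD/\cB$.

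\step{3. The outer blocks are the kernel of restriction to $N^\circ$.}
The category $\cB_{\ge y}$ is spanned by finitely many objects and their positive twists. So its restrictions to $V^{ss}$ have $\Gm$-weights at least $y/2\pi-\mathrm{const}$. The functor $\Psi$ does not change these weights. By~\eqref{e:drift}, every object of $\cB$ therefore restricts to zero on $V^{ss}$. Its support is closed and $\Gm$-invariant, so it vanishes on $N^\circ$.

Conversely, suppose $E\in\cD$ vanishes on $N^\circ$. The sections of degree zero in step 2 vanish outside $N^\circ$, so those of positive degree have no common zero on the support of $E$. Thus $E$ lies in the span of the $\Psi^{ja}E(l)$ with $l\ge1$. Since $\Psi$ preserves each $\cA(l)$, the image of $E$ in $\cD/\cB$ can have no lowest nonzero component. It is therefore zero.

Finally, morphisms from $E$ to $E'$ on $N^\circ$ are the direct limit of morphisms on $N$ from $E\otimes K_r$ to $E'$. Here $K_r\to\cO$ is the truncated Koszul complex on the $r$th powers of the sections of degree zero. Its cone vanishes on $N^\circ$, and $E\otimes K_r$ lies in $\cD$. It follows that $\cD/\cB\to D^b(N^\circ)$ is fully faithful.

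\step{4. The identification of $\cA$.}
Here we use the hypothesis on $[G,G]$. The quotient $V^{ss}/[G,G]$ is an open subscheme of $\operatorname{Spec}\C[V]^{[G,G]}$, and $X$ is its quotient by a torus with character lattice $C$. Consequently
\begin{equation}\label{e:gen}
\text{if $F\in D^b(X)$ and $R\Gamma(X,F\otimes c)=0$ for all $c\in C$, then $F=0$.}
\end{equation}

Let $A$ be the sum of the exceptional objects of $\cA$. For $j\ge1$ and $c\in C$ we have $\RHom(A(j),A\otimes c)=0$. By~\eqref{e:gen}, $p_*R\mathcal Hom(A(j),A)=0$. So at each point $x$ of $X$, the restriction $A_x$ to the fibre $[R_+/\Gm]$ satisfies $\RHom(A_x(j),A_x)=0$ for $j\ge1$.

Represent $A_x$ by a minimal complex of graded free modules, and suppose it is nonzero, with least and greatest twists $l$ and $l'$. Then $\RHom(A_x(l'-l),A_x)$ consists of the constant maps between the extreme terms, with zero differential. It is nonzero, so $l=l'$.

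Moreover $A_x\ne0$ for every $x$, because the $\cA(l)$ generate the structure sheaf. The weight components of the restriction of $A$ to $V^{ss}$ thus have disjoint closed supports which cover $X$. As $X$ is connected, only one weight $l$ occurs. Hence $A=p^*A'(l)$, where $A'\in D^b(X)$ has full support.

The functor $p^*$ is fully faithful, so $\cA$ is identified with a subcategory of $D^b(X)$. This subcategory is spanned by an exceptional collection, contains $A'$, and is preserved by $C$. If $F$ is right orthogonal to it, then $R\mathcal Hom(A',F)=0$ by~\eqref{e:gen}, and so $F=0$. The collection is therefore full.
\end{proof}

\section{Symplectic quotients at a generic level}\label{s:B}

\begin{proof}[Proof of theorem~B]
Let $G$ be the complexified group. By the shifting trick and the Kempf--Ness theorem, the quotient at $\xi$ is the GIT quotient of $V\times G/B$ for an ample linearized line bundle on $G/B$. Since $\xi$ is a regular value, its semistable points have finite stabilizers.

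For each factor $GL_k$ of $G$, enlarge $G$ by $GL_1\times\dots\times GL_{k-1}$ and enlarge $V$ by
\[
\Hom(\C,\C^2)\oplus\Hom(\C^2,\C^3)\oplus\dots\oplus\Hom(\C^{k-1},\C^k).
\]
The chains of injective maps, modulo the new factors, form the flag variety. Every ample linearized line bundle on it comes from a character of the enlarged group. Taking the quotient in stages identifies our orbifold with a linear quotient by the enlarged group.

If $\lambda_0$ has weight $a$ on $\C^k$, extend it by weight $a-k+j$ on $\C^j$. It then has positive weights on the enlarged representation. A stabilizer is a finite subgroup of $G$ which preserves a flag in each $\C^k$. An element of it which lies in the derived subgroup of the enlarged group has determinant one on every step of every flag. It is therefore unipotent and of finite order, hence trivial. So theorem~A applies.
\end{proof}

\section{Examples: Grassmannians and forms}\label{s:ex}

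Let $G=GL_k$ act on $V=\Hom(\C^n,\C^k)$, with $n>k$, so that $V\gq G$ is a Grassmannian. We may take $U=0$ and all $m_j=1$. A critical point is a $k$-tuple of numbers $\xi_a$ with $\xi_a^n=\pm e^{-t_a}$, and its critical value is $\prod_a(1+\xi_a)^n$. All of these tend to $1$ at infinity, so every point is inner. The zonotope is a cube of side $n$. The $n^k$ points of a window label the usual line bundles on $V\gq T=(\mathbb P^{n-1})^k$, and the $\binom nk$ strictly dominant ones give Kapranov's collection. In general there are outer points as well, and the mutations serve to separate them from the inner ones.

Now let $U(k)$ act on the space of forms of degree $d\ge3$ in $k\ge3$ variables. A general form has finite stabilizer, so the image of the moment map has interior. At a generic rational level in this image, the symplectic quotient is a compact moduli space of hypersurfaces in $\mathbb P^{k-1}$ together with a complete flag. Its complex dimension is $\binom{d+k-1}{d}-\binom{k+1}{2}$. Theorem~B gives it a full exceptional collection, for every $d$ and $k$ and in every chamber. The same holds for the generic quotients of $\C^{k_1}\otimes\dots\otimes\C^{k_r}$ by $U(k_1)\times\dots\times U(k_r)$.

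\end{document}
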